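\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ot}{\widetilde O}

\title{Finding a Maximum Clique in a Unit Disk Graph\\ in $\widetilde O(n^{4/3})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A unit disk graph has $n$ points of the plane as its vertices, and two points are adjacent when their distance is at most one. Espenant, Keil and Mondal showed that a maximum clique can be found from the points in $O(n^{2.5}\log n)$ time. The best known bound is now $O(n^{7/3+o(1)})$. We prove the following results.

\begin{enumerate}[-]
\item A maximum clique in a unit disk graph can be computed deterministically in $O(n^{4/3}\log^{O(1)}n)$ time. In terms of the clique number $\omega$, the running time is $O(n\log n+n\omega^{1/3}\log^{O(1)}(2\omega))$.

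\item The $O(n^{4/3}\log^{O(1)}n)$ bound holds for every norm in the plane, given an oracle that evaluates the boundary of the unit ball. In this generality it is optimal up to the polylogarithmic factor: every algorithm, even a randomized one, needs $\Omega(n^{4/3})$ evaluations.
\end{enumerate}
\end{abstract}

\section{Introduction}

The \emph{unit disk graph} of a set $P$ of $n$ points in the plane joins two points if their distance is at most one. It is the intersection graph of the disks of diameter one centered at these points. A \emph{clique} is thus a subset of $P$ of diameter at most one. We study how fast a largest clique can be found when $P$ is given.

The first polynomial-time algorithm, due to Clark, Colbourn and Johnson~\cite{CCJ}, takes $O(n^{4.5})$ time. Eppstein and Erickson~\cite{EE} reduced this to $O(n^3\log n)$, and Espenant, Keil and Mondal~\cite{EKM} to $O(n^{2.5}\log n)$. Chan observed that the latter algorithm can be implemented in $O(n^{7/3+o(1)})$ time (see~\cite{KM}). Tkachenko and Wang~\cite{TW} obtained the bound $O(n\log n+n\omega^{4/3+o(1)})$, where $\omega$ is the size of a maximum clique. They also gave a randomized $O(n^{15/7+o(1)})$-time algorithm for points in convex position. Very recently, da Fonseca, de Figueiredo and Pereira de S\'a~\cite{FFS} reached $O(n^{7/3+o(1)})$ expected time from the graph alone, and they report that nothing faster is known even when the points are given. Near-linear time has been achieved for $(1-\varepsilon)$-approximation~\cite{Gao}. For disks of arbitrary radii there are approximation schemes~\cite{Bonamy}, but to our knowledge the complexity of the exact problem is still open.

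\subsection*{Our Contribution}

\textbf{Unit disk graphs:} We give a deterministic algorithm that finds a maximum clique in $O(n^{4/3}\log^{O(1)}n)$ time (Theorem~\ref{thm:main}). This saves a factor of about $n$ over the best previous bound. The algorithm uses only the convexity of the disk. It therefore works for any norm, or equivalently, for the intersection graph of translates of any convex body. For the Euclidean norm we also obtain an output-sensitive bound, and an algorithm that finds $k$ points of minimum diameter (Corollary~\ref{cor:more}).

\textbf{Lower bound:} If the norm is part of the input and is accessed by evaluating the boundary of its unit ball, then $\Omega(n^{4/3})$ evaluations are necessary (Theorem~\ref{thm:lower}). Hence $4/3$ is the right exponent for general norms. The lower bound does not apply to algorithms designed for the Euclidean norm alone. It shows that a smaller exponent for that norm must rely on more than convexity.

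\section{Preliminaries}

We write $p=(p_x,p_y)$ for a point, and $\Ot(\cdot)$ hides factors that are polylogarithmic in $n$. For a graph $H$, $\alpha(H)$ is the size of a maximum independent set. A \emph{cover} of $H$ is a set of vertices that meets every edge.

Let $K$ be the unit ball of a norm, with coordinates scaled so that $K$ projects onto the interval $[-1,1]$ of the x-axis. Then
\[
K=\{(x,y): |x|\le 1,\ -\psi(-x)\le y\le \psi(x)\}
\]
for a concave function $\psi$ with $\psi(x)+\psi(-x)\ge0$. By concavity,
\begin{equation}\label{eq:concave}
\psi(v)+\psi(v')\ge\psi(u)+\psi(u')\quad\text{if $v,v'\in[u,u']\subseteq[-1,1]$ and $v+v'=u+u'$.}
\end{equation}
Let $G$ be the graph on $P$ in which $p$ and $q$ are adjacent if $p-q\in K$, and let $\omega$ be its clique number. Unit disk graphs are the case $\psi(x)=\sqrt{1-x^2}$, and translates of a convex body $T$ are the case $K=T-T$. We use the real RAM and charge unit time for an evaluation of $\psi$. In the Euclidean case the square roots occur only in comparisons, where they can be removed by squaring.

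A matrix $M(s,t)$, where $0\le s,t\le\sigma$, is \emph{simple unit-Monge} if there is a permutation $\pi$ of $\{1,\dots,\sigma\}$ such that
\[
M(s,t)=|\{i: i>s,\ \pi(i)\le t\}|.
\]
We always store such a matrix as its permutation. The \emph{min-plus product} of two matrices is $(M_1\odot M_2)(s,t)=\min_w\,(M_1(s,w)+M_2(w,t))$.

\begin{theorem}[Tiskin~\cite{Tiskin}]\label{thm:tiskin}
The min-plus product of two simple unit-Monge matrices is simple unit-Monge. Its permutation can be computed from those of the factors in $O(\sigma\log\sigma)$ time.
\end{theorem}

\section{Unit Disk Graphs in Any Norm}

In this section we compute a maximum clique of $G$ in $\Ot(n^{4/3})$ time.

The earlier geometric algorithms search over lenses. The points in a suitable intersection of two disks induce the complement of a bipartite graph, so their largest clique can be obtained from a maximum matching. Clark et al.~\cite{CCJ} examine $O(n^2)$ lenses. Eppstein and Erickson~\cite{EE} rotate a lens around each point and update the matching. Espenant et al.~\cite{EKM} use divide and conquer so that a merge step needs only $O(n)$ lenses. Chan's improvement handles one lens in $O(n^{4/3+o(1)})$ time by a biclique cover and a maximum flow.

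\subsection{Idea of Our Algorithm}

We replace the lenses by vertical strips of width one. The points in a strip need not induce the complement of a bipartite graph. Nevertheless, we define a bipartite graph $H$ on two copies of $P$, and show that a maximum clique can be read off from a maximum independent set of $H$ in the best strip (Section~\ref{sec:strip}).

There are $O(n)$ different strips, and we solve all of them together. We recursively cut $H$ into complete and edgeless pieces of total size $\Ot(n^{4/3})$ (Section~\ref{sec:tree}). For every subproblem we consider a two-parameter family of cover problems. Their optimal values are described by a simple unit-Monge matrix, and hence by one permutation (Section~\ref{sec:fronts}). The main step is to choose these families so that the matrix of a subproblem is the min-plus product of the matrices of its two parts (Section~\ref{sec:merge}). Theorem~\ref{thm:tiskin} then yields the matrix of $H$, which contains the answer for every strip (Section~\ref{sec:algo}).

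\subsection{Reducing the Problem to Vertical Strips}\label{sec:strip}

The graph $H$ has one \emph{row} and one \emph{column} for each point of $P$. A row $a$ and a column $b$ are adjacent if
\[
|a_x-b_x|>1\qquad\text{or}\qquad a_y-b_y>\psi(a_x-b_x).
\]
Thus $p-q\in K$ if and only if row $p$ is not adjacent to column $q$ and row $q$ is not adjacent to column $p$. For a real number $\xi$, let $P_\xi=\{p\in P:\xi\le p_x\le\xi+1\}$, and let $H_\xi$ be the subgraph induced by the rows and columns of $P_\xi$.

The next lemma is a case of the classical fact that a set in a normed plane extends to a body of constant width with the same diameter (see~\cite{Eggleston}). We include a short proof.

\begin{lemma}\label{lem:width}
Every clique of $G$ lies in a compact convex set $Q$ such that $Q-Q\subseteq K$ and the projection of $Q$ on the x-axis has length exactly one.
\end{lemma}
\begin{proof}
By Zorn's lemma, the clique lies in an inclusion-maximal set $Q$ with $Q-Q\subseteq K$. The closed convex hull of $Q$ has the same property, so $Q$ is compact and convex. Suppose that its projection lies in an open interval $(x_0,x_1)$ with $x_1=x_0+1$.

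Each set $p+K$ with $p\in Q$ meets the line $x=x_1$ in a nonempty closed segment. By the maximality of $Q$ these segments have no common point, so two of them are disjoint. The same holds for the line $x=x_0$. Hence there are $p,q,p',q'\in Q$ with
\[
q_y-p_y>\psi(x_1-p_x)+\psi(q_x-x_1),\qquad
q'_y-p'_y>\psi(x_0-p'_x)+\psi(q'_x-x_0).
\]
By~\eqref{eq:concave},
\begin{align*}
\psi(x_1-p_x)+\psi(q'_x-x_0)&\ge\psi(1)+\psi(q'_x-p_x),\\
\psi(q_x-x_1)+\psi(x_0-p'_x)&\ge\psi(-1)+\psi(q_x-p'_x).
\end{align*}
Since $\psi(1)+\psi(-1)\ge0$, the four inequalities give
$(q'_y-p_y)+(q_y-p'_y)>\psi(q'_x-p_x)+\psi(q_x-p'_x)$.
This is impossible because $q'-p$ and $q-p'$ belong to $K$.
\end{proof}

The following formula resembles Fulkerson's reduction from antichains to bipartite matching~\cite{Fulkerson}. Our relation is not transitive, and the choice of the strip makes up for this.

\begin{lemma}\label{lem:strip}
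We have $\omega=\max_\xi\,(\alpha(H_\xi)-|P_\xi|)$. For a maximizing $\xi$ and a maximum independent set of $H_\xi$, the points whose row and column both belong to that set form a maximum clique.
\end{lemma}
\begin{proof}
Let $I$ be independent in $H_\xi$. At least $|I|-|P_\xi|$ points have both copies in $I$, and these points form a clique.

Conversely, apply Lemma~\ref{lem:width} to a maximum clique, and let $[\xi,\xi+1]$ be the projection of $Q$. Put a row of $H_\xi$ into $I$ if it is equal to or vertically below a point of $Q$. Put a column into $I$ if it is equal to or vertically above a point of $Q$. For a row $a$ and a column $b$ of $I$, let $p$ and $q$ be such points of $Q$. Then $a_y-b_y\le p_y-q_y\le\psi(a_x-b_x)$, so $I$ is independent. Every point of $P_\xi$ has a copy in $I$, and every point of the clique has two. Thus $|I|\ge|P_\xi|+\omega$.
\end{proof}

\subsection{Decomposing the Graph $H$}\label{sec:tree}

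Order the rows by decreasing x-coordinate and the columns by increasing x-coordinate, breaking ties arbitrarily. We denote both orders by $<$ and speak of \emph{earlier} and \emph{later} vertices.

\begin{lemma}\label{lem:orders}
For each row $a$ there is a linear order $\prec_a$ on the columns, with $O(1)$-time comparisons, such that the neighbors of $a$ form a prefix of $\prec_a$ and
\[
a<a',\quad b<b',\quad b'\prec_a b\qquad\text{imply}\qquad b'\prec_{a'}b.
\]
The same holds with rows and columns exchanged.
\end{lemma}
\begin{proof}
Let $\kappa_b(x)=(0,\,b_y+\psi(x-b_x))$ if $|x-b_x|\le1$, and let $\kappa_b(x)=(-|x-b_x|,\,b_y)$ otherwise. We compare these pairs lexicographically. The order $\prec_a$ sorts the columns by $\kappa_b(a_x)$, with ties broken by $<$. A column $b$ is adjacent to $a$ exactly when $\kappa_b(a_x)<(0,a_y)$, so the neighbors form a prefix.

Let $b<b'$. We must show that the inequality $\kappa_{b'}(x)<\kappa_b(x)$ is preserved when $x$ decreases. If $b_x=b'_x$, then it does not depend on $x$. Otherwise let $J=[b'_x-1,b_x+1]$ if this interval is nonempty, and let $J=\{(b_x+b'_x)/2\}$ if not. The inequality holds to the left of $J$ and fails to the right of $J$. If $J$ has more than one point, then $\psi(x-b'_x)-\psi(x-b_x)$ is nondecreasing on $J$ by~\eqref{eq:concave}, which proves the claim.

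The reflection $p\mapsto-p$ exchanges the roles of rows and columns, both in the definition of $H$ and in that of $<$.
\end{proof}

A \emph{block} $(A,B)$ is the subgraph of $H$ induced by a nonempty set $A$ of rows and a nonempty set $B$ of columns. Its \emph{size} is $|A|+|B|$. Neighborhoods $N(\cdot)$ are taken in the block under discussion. Two rows, or two columns, \emph{cross} if neither of their neighborhoods contains the other. The following remark is immediate from Lemma~\ref{lem:orders}. It shows that the neighborhoods are ABA-free in the sense of Keszegh and P\'alv\"olgyi~\cite{KP}.

\begin{remark}\label{rem:cross}
If $e<e'$ cross, then every vertex of $N(e)\setminus N(e')$ is earlier than, and crosses, every vertex of $N(e')\setminus N(e)$.
\end{remark}

An ordered partition $(A_1,A_2)$ of the rows of a block is a \emph{legal cut} if $a<a'$ whenever $a\in A_1$ crosses $a'\in A_2$. It produces the blocks $(A_1,B)$ and $(A_2,B)$. Legal cuts of the columns are defined in the same way. A cut with an empty part is simply skipped. For example, \emph{halving} the rows, that is, separating the earlier half from the later half, is legal.

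A \emph{cut tree} is a binary tree of blocks in which the children of each internal node arise from a legal cut. Its \emph{weight} is the total size of its nodes. We build one by the usual primal--dual scheme for problems on points and lines. Splitting by the number of inversions goes back to the cuttings of Matou\v{s}ek~\cite{Matousek} and Agarwal~\cite{Agarwal}, and Chan~\cite{Chan} obtained $\Ot(n^{4/3})$ bounds for incidences with pseudo-lines. Here we need in addition that every cut is legal.

\begin{lemma}\label{lem:partial}
Given a block with $m$ rows and $\ell$ columns and an integer $k\ge1$, one can construct a cut tree for it of depth $\Ot(1)$, with weight and construction time $\Ot(m+\ell+\ell^2/k)$, that has the following properties. Each leaf is known to be complete bipartite, is known to be edgeless, or is marked \emph{open}. Each open leaf has at most $32k$ columns, and the open leaves have $\Ot(m)$ rows in total.
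\end{lemma}
\begin{proof}
Let $a^-$ and $a^+$ be the earliest and the latest row of a block. An \emph{inversion} of the block is a pair of its columns that $\prec_{a^-}$ and $\prec_{a^+}$ order differently. Inversions can be counted in near-linear time by merge sort. By Lemma~\ref{lem:orders}, two columns change their order in $\prec_a$ at most once as $a$ increases. Hence the total number of inversions does not grow when we halve the rows, cut the columns, or remove rows.

Initially the given block is open. We proceed in rounds. In a round, every open leaf with $\ell'>32k$ columns goes through two steps.

\smallskip\noindent\textbf{Step 1 (Reducing the inversions):} Halve the rows recursively until each resulting block has at most $\ell'k$ inversions. A block with one row has none.

\smallskip\noindent\textbf{Step 2 (Reducing the columns):} For each block from Step~1, let $r^-(b)$ and $r^+(b)$ be the ranks of $b$ among its columns in $\prec_{a^-}$ and $\prec_{a^+}$. Put
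\[
d=\lceil\sqrt{\ell'k}\,\rceil,\qquad \delta(b)=\lceil r^+(b)/d\rceil-\lceil r^-(b)/d\rceil .
\]
If $b<b'$ cross, then Lemma~\ref{lem:orders} gives $r^-(b)<r^-(b')$ and $r^+(b)>r^+(b')$, so $\delta(b)\ge\delta(b')$. We can therefore use legal cuts to separate the five classes $\delta\ge2$, $\delta=1$, $\delta=0$, $\delta=-1$ and $\delta\le-2$. A column $b$ belongs to at least $|r^+(b)-r^-(b)|$ inversions. Thus the first and last classes have at most $2\ell'k/d\le2d$ columns, and we leave their blocks open.

Divide each of the other three classes into groups according to $\lceil r^-(b)/d\rceil$. A group has at most $d$ columns. Since $\delta$ is constant on the class, lower groups precede higher groups in both $\prec_{a^-}$ and $\prec_{a^+}$, and hence in $\prec_a$ for every row $a$ of the block. Let $B'$ and $B''$ be the unions of the lower and the higher half of the groups. A row with a neighbor in $B''$ is adjacent to all of $B'$. In particular no column of $B'$ crosses a column of $B''$, and we make the legal cut $(B',B'')$.

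From the block of $B'$, cut off the rows that have a neighbor in $B''$ as a complete leaf. From the block of $B''$, cut off all the other rows as an edgeless leaf. These cuts are legal because the rows cut off cross no row of their block. Each row now remains in only one of the two blocks. We recurse until single groups are left, and their blocks are open.

To decide whether $a$ has a neighbor in $B''$, it suffices to test the first column of $B''$ in $\prec_a$. By Lemma~\ref{lem:orders}, this column is nondecreasing in $a$. It can thus be found for all rows in near-linear time, by scanning the median row and recursing on both sides.

\smallskip
We now bound the cost. A round replaces a leaf with $\ell'$ columns by open leaves with at most $2d\le4\sqrt{\ell'k}$ columns. So the ratio $\ell'/(16k)$ drops to at most its square root, and there are at most $\lceil\log_2\log_2n\rceil$ rounds. A round multiplies the total number of rows in open leaves by at most five. This number therefore stays $O(m\log^3n)$.

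Each round consists of $O(\log n)$ levels of cuts. At all times the blocks still being processed have at most $\ell^2$ inversions in total. Their total number of columns grows only in Step~1, where a cut adds $\ell'$ columns and is applied to a block with more than $\ell'k$ inversions. Thus one level adds at most $\ell^2/k$ columns. Every level therefore has total size $\Ot(m+\ell+\ell^2/k)$, and it is processed in time near-linear in its size.
\end{proof}

\begin{lemma}\label{lem:tree}
In $\Ot(n^{4/3})$ time one can construct a cut tree for $H$ of depth $\Ot(1)$ and weight $\Ot(n^{4/3})$ in which every leaf is complete bipartite or edgeless.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:partial} with $k=\lceil n^{2/3}\rceil$. The open leaves have $\Ot(n)$ rows in total and $O(n^{2/3})$ columns each. Halve their rows until each has at most $n^{1/3}$ rows. This takes $\Ot(n^{2/3})$ cuts. If the resulting blocks have $m_j$ rows and $\ell_j$ columns, then
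\[
\sum_j\ell_j=\Ot(n^{4/3}),\qquad \sum_j m_j^2\le n^{1/3}\sum_jm_j=\Ot(n^{4/3}).
\]
Apply Lemma~\ref{lem:partial} to each of them with $k=1$ and with rows and columns exchanged. The cost is $\sum_j\Ot(\ell_j+m_j^2)=\Ot(n^{4/3})$, and every open leaf now has at most $32$ rows. Halve these down to single rows. In a block with one row no two columns cross, so we may finally separate the neighbors of the row from its non-neighbors.
\end{proof}

\subsection{Encoding Covers by a Permutation}\label{sec:fronts}

Consider any bipartite graph with rows $A$ and columns $B$, and let $\sigma=|A|+|B|$. A \emph{front} $f$ is a linear order of $A\cup B$, read from bottom to top. For $0\le s\le\sigma$, let $f_s$ consist of the columns that are among the lowest $s$ vertices and the rows that are not. Thus $f_0=A$ and $f_\sigma=B$.

A row \emph{leads} the rows below it, and a column \emph{leads} the columns above it. We write $e\lhd_f e'$ if $e$ leads $e'$ in $f$. In that case every $f_s$ that contains $e'$ also contains $e$.

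For two fronts $f$ and $g$, let $\tau(s,t)$ be the minimum size of a cover that contains $f_s\cup g_t$. The \emph{cover matrix} of the graph with respect to $(f,g)$ is
\[
M(s,t)=\tau(s,t)-|f_s\cap B|-|g_t\cap A|.
\]

\begin{lemma}\label{lem:monge}
Every cover matrix is simple unit-Monge. Inserting an isolated vertex into the graph and the two fronts inserts the pair (its rank in $f$, its rank in $g$) into the permutation, with the other ranks shifted accordingly.
\end{lemma}
\begin{proof}
Let $s\le s'$ and $t\le t'$, and take covers $C\supseteq f_s\cup g_{t'}$ and $C'\supseteq f_{s'}\cup g_t$. The rows of $C\cup C'$ and the columns of $C\cap C'$ form a cover that contains $f_s\cup g_t$. The rows of $C\cap C'$ and the columns of $C\cup C'$ form a cover that contains $f_{s'}\cup g_{t'}$. Hence $\tau(s,t)+\tau(s',t')\le\tau(s,t')+\tau(s',t)$, and the integers
\[
M(i-1,j)+M(i,j-1)-M(i-1,j-1)-M(i,j),\qquad 1\le i,j\le\sigma,
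\]
are nonnegative. Since $A$ and $B$ are covers, we have $M(0,t)=t$, $M(s,\sigma)=\sigma-s$ and $M(s,0)=M(\sigma,t)=0$. So these integers sum to one for each fixed $i$ and for each fixed $j$, and they form a permutation matrix. Their sum over $i>s$ and $j\le t$ is $M(s,t)$.

An isolated row adds one to $M(s,t)$ if it lies in $f_s\setminus g_t$, and an isolated column does so if it lies in $g_t\setminus f_s$. Otherwise they add nothing. In both cases the condition says that the vertex has rank greater than $s$ in $f$ and at most $t$ in $g$.
\end{proof}

Let $M_1$ and $M_2$ be the cover matrices of two further graphs on $A\cup B$ with respect to $(f,h)$ and $(h,g)$, and let $\tau_1$ and $\tau_2$ be their cover sizes. By the definition of a cover matrix, $M=M_1\odot M_2$ is equivalent to
\begin{equation}\label{eq:merge}
\tau(s,t)=\min_w\,\bigl(\tau_1(s,w)+\tau_2(w,t)-|h_w|\bigr)\qquad\text{for all $s,t$.}
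\end{equation}

\begin{lemma}\label{lem:leaf}
The cover matrix of an edgeless or complete bipartite graph can be computed in $O(\sigma\log\sigma)$ time.
\end{lemma}
\begin{proof}
The edgeless case follows from Lemma~\ref{lem:monge}. In the complete case, obtain $h$ from $f$ by moving all columns below all rows. By Theorem~\ref{thm:tiskin}, it suffices to verify~\eqref{eq:merge} with two edgeless graphs. Every $h_w$ contains $A$ or $B$, so
\[
\tau(s,t)\le|f_s\cup h_w\cup g_t|\le|f_s\cup h_w|+|h_w\cup g_t|-|h_w|.
\]
Both $A\cup f_s$ and $B\cup f_s$ occur as sets $h_w$. For them the right side is $|A\cup f_s\cup g_t|$ and $|B\cup f_s\cup g_t|$, and the smaller of these is $\tau(s,t)$.
\end{proof}

\subsection{Merging Two Subproblems}\label{sec:merge}

A pair $(f,g)$ of fronts of a block is \emph{admissible} if the following conditions hold. Here $e$ and $e'$ are two rows or two columns.
\begin{enumerate}[(F1)]
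\item If a row is above a column in $f$ or in $g$, then they are adjacent.
\item If $e<e'$ cross, then $e\lhd_f e'$ and $e'\lhd_g e$.
\item If $N(e')\subsetneq N(e)$, then $e$ leads $e'$ in at least one of $f$ and $g$.
\end{enumerate}

Fix a block $(A,B)$, an admissible pair $(f,g)$ and a legal cut. Exchanging rows with columns and turning the fronts upside down preserves admissibility, the family of sets $f_s$, and equation~\eqref{eq:merge}. We may therefore assume that the cut is a partition $(A_1,A_2)$ of the rows.

To \emph{sort} one side of the block \emph{along} a list of the other side means the following. Of two vertices, the one that leads is the one adjacent to the first element of the list on which their neighborhoods differ. Vertices with equal neighborhoods keep their order from $f$.

We define the \emph{middle front} $h$ in three steps. First sort the columns along the list consisting of $A_2$ in increasing order followed by $A_1$ in decreasing order. Then sort the rows along the resulting list of columns, from bottom to top. Finally, let $p(a)$ be the length of the longest prefix of this column list that is contained in $N(a)$. Higher rows have values of $p$ that are at least as large, so we can merge the two orders with each row $a$ above exactly $p(a)$ columns.

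\begin{lemma}\label{lem:middle}
The middle front has the following properties.
\begin{enumerate}[(H1)]
\item We have $e\lhd_h e'$ if $N(e')\subsetneq N(e)$, and also if $N(e')=N(e)$ and $e$ leads $e'$ in both $f$ and $g$.
\item Let $b<b'$ be crossing columns. If $N(b)\setminus N(b')$ meets $A_2$, then $b\lhd_h b'$. If $N(b')\setminus N(b)$ meets $A_1$, then $b'\lhd_h b$.
\item Let $a<a'$ be crossing rows. If both are in $A_2$, then $a\lhd_h a'$. If both are in $A_1$, then $a'\lhd_h a$.
\item A row is above a column $b$ if and only if it is adjacent to $b$ and to all columns that lead $b$.
\end{enumerate}
Moreover, the restriction of $(f,h)$ is admissible for $(A_1,B)$, and the restriction of $(h,g)$ is admissible for $(A_2,B)$.
\end{lemma}
\begin{proof}
Properties (H1) and (H4) hold by construction.

For (H2), let $X=N(b)\setminus N(b')$ and $Y=N(b')\setminus N(b)$. By Remark~\ref{rem:cross}, each row of $X$ crosses and is earlier than each row of $Y$. If $X$ meets $A_2$, then the first row of $X\cup Y$ in our list lies in $X$. If some $y\in Y$ lies in $A_1$, then $X\subseteq A_1$ because the cut is legal. Then $y$ is listed before all of $X$, so the first row lies in $Y$.

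For (H3), any $b\in N(a)\setminus N(a')$ and $b'\in N(a')\setminus N(a)$ cross and satisfy $b<b'$. If $a\in A_2$, then (H2) gives $b\lhd_hb'$ for all such pairs, and so $a\lhd_ha'$. If $a'\in A_1$, then $b'\lhd_hb$ for all such pairs, and so $a'\lhd_ha$.

Legality, (F1)--(F3) and (H1)--(H4) are unchanged if we reverse $<$ on both sides and exchange $A_1$ with $A_2$ and $f$ with $g$. By this \emph{reversal symmetry}, it remains to check admissibility for $(A_1,B)$.

Condition (F1) for $h$ follows from (H4). Vertices that cross in $(A_1,B)$ also cross in $(A,B)$, so (F2) follows from (F2) for $f$, (H2) and (H3). For rows, (F3) follows from (H1). Now let $b$ and $b'$ be columns with $N(b')\cap A_1\subsetneq N(b)\cap A_1$. If they do not cross in $(A,B)$, then $b\lhd_hb'$ by (H1). If they cross and $b<b'$, then $b\lhd_fb'$. If they cross and $b'<b$, then $b\lhd_hb'$ by (H2).
\end{proof}

Let $H_i$ be the block $(A_i,B)$ together with the remaining rows of $A$ as isolated vertices. Let $M$, $M_1$ and $M_2$ be the cover matrices of $(A,B)$, $H_1$ and $H_2$ with respect to $(f,g)$, $(f,h)$ and $(h,g)$.

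\begin{lemma}\label{lem:merge}
$M=M_1\odot M_2$.
\end{lemma}
\begin{proof}
We prove~\eqref{eq:merge}. The union of a cover of $H_1$ and a cover of $H_2$ is a cover of $(A,B)$. If both contain $h_w$, then they share at least $|h_w|$ vertices. Hence the left side of~\eqref{eq:merge} is at most the right side.

For the converse, let $C\supseteq f_s\cup g_t$ be a cover of size $\tau(s,t)$, and let $I$ be the independent set $(A\cup B)\setminus C$. Define
\[
Z_1=A_1\cap g_t\cap(f_s\cup N(I)),\qquad Z_2=A_2\cap f_s\cap(g_t\cup N(I)).
\]
Let $z$ be the lowest vertex of $(I\cap B)\cup Z_1\cup Z_2$ in $h$, and let $w$ be the number of vertices below $z$. If that set is empty, let $w=|A|+|B|$. In either case $h_w$ contains $Z_1\cup Z_2$ and contains no column of $I$. Put
\begin{align*}
R_1&=A_1\setminus(f_s\cup h_w\cup N(I)), & C_1&=f_s\cup h_w\cup(A_1\setminus R_1)\cup N(R_1),\\
R_2&=A_2\setminus(g_t\cup h_w\cup N(I)), & C_2&=g_t\cup h_w\cup(A_2\setminus R_2)\cup N(R_2).
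\end{align*}
Then $C_i$ is a cover of $H_i$. We will prove two claims.
\begin{enumerate}[(a)]
\item No row $a\in I$ belongs to $h_w$.
\item Every column $b\in(f_s\cup N(R_1))\cap(g_t\cup N(R_2))$ belongs to $h_w$.
\end{enumerate}

The claims imply the lemma. By (a), $h_w$ avoids $I$ and $I\cap A_i\subseteq R_i$. Also $N(R_i)$ avoids $I$. Thus $C_1\cup C_2\subseteq C$. A row of $A_i\setminus h_w$ that lies in $C_1\cap C_2$ would lie in $Z_i\subseteq h_w$, which is absurd. With (b), this gives $C_1\cap C_2=h_w$. Therefore $\tau_1(s,w)+\tau_2(w,t)-|h_w|\le|C_1\cup C_2|\le\tau(s,t)$.

If $z$ does not exist, then $h_w=B$ and both claims are clear. Otherwise we must show that $a$ and $b$ are below $z$ in $h$.

\smallskip\noindent\textbf{Case 1 ($z$ is a column of $I$):} The row $a$ is not adjacent to $z$, so it is below $z$ by (H4). The column $b$ is not in $I$, so $b\ne z$. We show that $b\lhd_hz$.

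If $N(z)\subsetneq N(b)$, this is (H1). If $N(b)\subseteq N(z)$, then $b$ has no neighbor in $R_1\cup R_2$, and so $b\in f_s\cap g_t$. Since $z\notin f_s\cup g_t$, the column $b$ leads $z$ in both $f$ and $g$. Then $N(b)=N(z)$ by (F3), and (H1) applies.

Suppose finally that $b$ and $z$ cross. By reversal symmetry, assume that $b<z$. Then $z\lhd_gb$ by (F2), so $b\notin g_t$. Hence $b$ has a neighbor in $R_2$. This row is not adjacent to $z$, and (H2) gives $b\lhd_hz$.

\smallskip\noindent\textbf{Case 2 ($z$ is a row):} By reversal symmetry, assume that $z\in Z_1$. Then $z\in g_t$, so $z$ leads every row outside $g_t$ in $g$. If such a row crosses $z$, then it is earlier than $z$ by (F2). As the cut is legal, we obtain:
\begin{equation}\label{eq:star}
\text{a row outside $g_t$ that crosses $z$ is earlier than $z$ and belongs to $A_1$.}
\end{equation}

For (a) we need $z\lhd_ha$. If $a$ crosses $z$, this follows from~\eqref{eq:star} and (H3). If $N(a)\subsetneq N(z)$, it follows from (H1). If $N(z)\subseteq N(a)$, then $z\notin N(I)$, so $z\in f_s$. Thus $z$ leads $a$ in both $f$ and $g$. Then $N(z)=N(a)$ by (F3), and (H1) applies.

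For (b) we first show that $z$ is adjacent to $b$. If $b\in g_t$, then $z$ is above $b$ in $g$, and (F1) applies. Otherwise $b$ has a neighbor $r\in R_2$. By~\eqref{eq:star}, $r$ does not cross $z$. Since $z\in h_w$ and $r\notin h_w$, we have $z\lhd_hr$, so (H1) excludes $N(z)\subsetneq N(r)$. Hence $N(r)\subseteq N(z)$, and again $z$ is adjacent to $b$.

By (H4), it remains to exclude a column $c\lhd_hb$ that is not adjacent to $z$. For such a column we have $z\in N(b)\setminus N(c)$, so $b$ and $c$ cross by (H1). If $c<b$, then (H2) gives $b\lhd_hc$ because $z\in A_1$. So $b<c$, and $c\lhd_gb$ by (F2). If $b\in g_t$, then $c\in g_t$, and $c$ is adjacent to $z$ by (F1). If $b\notin g_t$, then the row $r\in A_2$ lies in $N(b)\setminus N(c)$, and (H2) gives $b\lhd_hc$. Both conclusions contradict the choice of $c$.
\end{proof}

\subsection{Computing a Maximum Clique}\label{sec:algo}

The middle front is defined through neighborhoods that we cannot afford to list. We compute it from the cut tree instead.

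\begin{lemma}\label{lem:sort}
Let $v$ be an internal node of the tree of Lemma~\ref{lem:tree}, and let $W_v$ be the weight of its subtree. Given the fronts of $v$, its middle front can be computed in $\Ot(W_v)$ time.
\end{lemma}
\begin{proof}
We show how to sort the columns along an arbitrary list of the rows. Sorting the rows is symmetric. For a column $b$ and a prefix $R$ of the list, the \emph{signature} of $N(b)\cap R$ consists of its cardinality and the sum of the ranks of its rows in the order $<$.

Suppose that $N(b)\cap R$ and $N(b')\cap R$ have the same signature. Then their two set differences have equal cardinalities and equal rank sums. If these differences were nonempty, then by Remark~\ref{rem:cross} one would lie entirely before the other in $<$, and their sums would differ. So the signatures are equal exactly when the sets are equal.

The leaves below $v$ partition the row--column pairs of its block. For each complete leaf, store its rows in list order together with prefix sums of their ranks. If $b$ lies in $d(b)$ leaves, then we obtain a signature for $b$ in $O(d(b)\log n)$ time. Binary search on $R$ finds the first row on which $b$ and $b'$ differ, if there is one. Thus a comparison takes $O((d(b)+d(b'))\log^2n)$ time.

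We sort with Batcher's network~\cite{Batcher}, whose depth is $O(\log^2n)$. Each column then takes part in $O(\log^2n)$ comparisons, and $\sum_bd(b)\le W_v$. Finally, each value $p(a)$ is found by binary search on the cardinalities in the signatures of $a$.
\end{proof}

We now describe the whole algorithm. For the root $H$, let $f$ sort the vertices by the keys $a_x$ for rows and $b_x+1$ for columns. Let $g$ sort them by the keys $-a_x$ and $1-b_x$. Among equal keys, put rows below columns. Break the remaining ties so that earlier vertices lead in $f$ and later vertices lead in $g$.

Then $e<e'$ always implies $e\lhd_fe'$ and $e'\lhd_ge$, which gives (F2) and (F3). If a row $a$ is above a column $b$ in either front, then $|a_x-b_x|>1$, which gives (F1). For each $\xi$ there are $s$ and $t$ with
\[
f_s=\{a:a_x>\xi+1\}\cup\{b:b_x<\xi\},\qquad g_t=\{a:a_x<\xi\}\cup\{b:b_x>\xi+1\},
\]
where $a$ ranges over rows and $b$ over columns. The union of these sets consists of the vertices outside $H_\xi$, so
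\begin{equation}\label{eq:alpha}
\alpha(H_\xi)=2n-\tau(s,t).
\end{equation}

Build the tree of Lemma~\ref{lem:tree}. From the root downward, compute the middle front of each internal node and pass the restricted fronts to its children. They are admissible by Lemma~\ref{lem:middle}. The tree has depth $\Ot(1)$, so this takes $\sum_v\Ot(W_v)=\Ot(n^{4/3})$ time.

Next compute the cover matrices from the leaves upward. At a leaf use Lemma~\ref{lem:leaf}. At an internal node, insert the isolated vertices into the permutations of the children by Lemma~\ref{lem:monge}, and multiply them by Lemma~\ref{lem:merge} and Theorem~\ref{thm:tiskin}. Each node takes time near-linear in its size.

There are $O(n)$ distinct pairs $(s,t)$ in~\eqref{eq:alpha}. Their matrix entries are dominance counts in the permutation of the root, and can all be computed in $O(n\log n)$ time. Lemma~\ref{lem:strip} now gives $\omega$ and a best strip.

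To obtain the clique, we recover a cover that attains $\tau(s,t)$. At an internal node, compute $M_1(s,\cdot)$ and $M_2(\cdot,t)$ by scanning the two permutations, and choose a minimizing $w$. Recurse in the two children with the restrictions of $(f_s,h_w)$ and $(h_w,g_t)$. By~\eqref{eq:merge}, the union of their covers with $f_s\cup h_w\cup g_t$ is optimal. At an edgeless leaf take $f_s\cup g_t$, and at a complete leaf take the smaller of $A\cup f_s\cup g_t$ and $B\cup f_s\cup g_t$. Each node is visited once. By Lemma~\ref{lem:strip}, the points with no copy in the final cover form a maximum clique.

\begin{theorem}\label{thm:main}
Given $n$ points in the plane, a maximum clique in their unit disk graph can be computed deterministically in $O(n^{4/3}\log^{O(1)}n)$ time. The same holds for every norm, if an evaluation of $\psi$ takes unit time.
\end{theorem}

\begin{corollary}\label{cor:more}
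For $n$ points in the Euclidean plane, a maximum clique in the unit disk graph can be computed in $O(n\log n+n\omega^{1/3}\log^{O(1)}(2\omega))$ time. For any $k\le n$, a subset of $k$ points of minimum diameter can be computed in $\Ot(n^{4/3})$ time.
\end{corollary}
\begin{proof}
As in~\cite{TW}, distribute the points over grid cells of side $1/2$ in $O(n\log n)$ time. A cell contains at most $\omega$ points, and a clique that meets a cell lies in the $O(1)$ cells around it. Apply Theorem~\ref{thm:main} to this neighborhood of every nonempty cell. The instances have $O(\omega)$ points each and $O(n)$ points in total.

For the second statement, perform a binary search over the ranks of the pairwise distances. A distance of given rank can be selected in $O(n^{4/3}\log^2n)$ time~\cite{KS}. After scaling, Theorem~\ref{thm:main} decides whether some $k$ points have at most that diameter.
\end{proof}

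\section{A Lower Bound for Arbitrary Norms}

In this section the algorithm receives $P$ explicitly and learns about $K$ only by evaluating $\psi$. We first construct a graph with $\Omega(n^{4/3})$ non-edges such that adding any one of them increases the clique number. We then move the points so that each of these pairs depends on its own part of the boundary of $K$.

A grid under a parabolic norm is Valtr's example with many unit distances~\cite{Valtr}. B\'ilka et al.~\cite{Bilka} showed that a Minkowski sum of two $n$-point sets can contain $\Omega(n^{4/3})$ points in convex position. We use the ideas of both constructions.

\subsection{A Graph with Many Critical Pairs}

Let $q\ge2$ be an integer and let $k=2q+1$. Put
\[
L=\{(x,y):|y|\le k^2-x^2\},\qquad
P_0=\{(x,y)\in\mathbb Z^2:|x|\le2q,\ |y|\le3q^2+2q\}.
\]
Thus $|P_0|=\Theta(q^3)$. Let $G_0$ join two points of $P_0$ if their difference lies in the interior of $L$. A pair $(a,b)$ of points of $P_0$ is \emph{special} if $a-b=(d,k^2-d^2)$ with $|d|\le q$. Special pairs are not adjacent. A special pair is \emph{critical} if adding it as an edge increases the clique number.

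\begin{lemma}\label{lem:critical}
There are $\Omega(q^4)$ critical pairs.
\end{lemma}
\begin{proof}
Suppose that a clique occupies $w$ vertical lines. Then $w\le k$. Let $t_i$ and $l_i$ be its largest and smallest y-coordinate on the $i$th of these lines from the left. The lines $i$ and $w+1-i$ are at least $|2i-w-1|$ apart. So the size of the clique is at most
\[
\sum_{i=1}^w(t_i-l_{w+1-i}+1)\le\sum_{i=1}^w\bigl(k^2-(2i-w-1)^2\bigr)=wk^2-\frac{w^3-w}{3}.
\]
This expression increases with $w$ for $w\le k$. Its value at $w=k$ is $S=\sum_{i=-q}^q(k^2-4i^2)$.

Let $u_i=2q(q+1)-2i^2$ and $C=\{(i,y)\in\mathbb Z^2:|i|\le q,\ |y|\le u_i\}$. Then
\[
u_i+u_j+1=k^2-(i-j)^2-(i+j)^2 .
\]
Hence $C$ is a clique of size $S$, and $S$ is the clique number. The same identity shows that $a=(i,u_i+1)$ is adjacent to every point of $C$ except $b=(-i,-u_i)$. Since $a-b=(2i,k^2-4i^2)$, the pair $(a,b)$ is critical for $|i|\le q/2$.

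The set $C\cup\{a\}$ stays inside $P_0$ under every integer translation $(s,t)$ with $|s|\le q$ and $|t|<q^2$. Different triples $(i,s,t)$ give different critical pairs.
\end{proof}

\subsection{Separating the Critical Pairs}

\begin{lemma}\label{lem:perturb}
There are a perturbation $P$ of $P_0$, a unit ball $K_0$, and a unit ball $K_e$ for each special pair $e$, with the following properties. The graph of $P$ is $G_0$ under $K_0$ and $G_0+e$ under $K_e$. All these balls have the same projection on the x-axis. The upper boundaries of $K_0$ and $K_e$ differ only over an interval $J_e$, and these intervals are pairwise disjoint.
\end{lemma}
\begin{proof}
The body $L$ is strictly convex, so any boundary point can be removed by cutting off an arbitrarily small cap. In this way remove, symmetrically, all lattice points on its boundary other than $\pm(d,k^2-d^2)$ with $|d|\le q$. Choose the caps so that their closures contain no further lattice points, and call the result $L'$. Differences of adjacent points lie in the interior of $L'$. Differences of special pairs, and their negatives, lie inside parabolic arcs of its boundary. All other differences of non-adjacent points lie outside $L'$.

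For a point $(x,y)\in P_0$ with $y>0$, put $Y=y+x^2$. For a point $(x',y')\in P_0$ with $y'<0$, put $Z=y'-x'^2+k^2$. For a small $\varepsilon>0$, move these points as follows:
\begin{align*}
(x,y)&\mapsto(\tilde x,\ Y-\tilde x^2), & \tilde x&=x+\varepsilon Y,\\
(x',y')&\mapsto(\tilde x',\ \tilde Z+\tilde x'^2-k^2), & \tilde x'&=\frac{x'}{1+2\varepsilon x'},\quad \tilde Z=\frac{Z}{1+2\varepsilon x'}.
\end{align*}
Points on the x-axis stay fixed. The movement tends to zero with $\varepsilon$.

Consider a special pair $(x,y),(x',y')$. Since $y-y'\ge k^2-q^2>3q^2+2q$, we have $y>0>y'$. The equation $y-y'=k^2-(x-x')^2$ is equivalent to $Y=2xx'+Z$. This implies $Y=2\tilde x\tilde x'+\tilde Z$, so the new difference lies on the same parabola. Its x-coordinate is the rational function
\[
\tilde x-\tilde x'=(x-x')+(Y+2x'^2)\,\varepsilon-4x'^3\varepsilon^2+\cdots .
\]
The displayed coefficients determine $x'$, $x$ and $Y$, and hence the pair. So, except for finitely many $\varepsilon$, the special pairs $e$ have distinct difference vectors $v_e$.

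Fix such an $\varepsilon$, small enough that every $v_e$ remains inside a parabolic arc of the upper boundary of $L'$, and that interior and exterior differences remain so. Cut off a small cap around each $v_e$ and the opposite cap around $-v_e$. Choose them so that they contain no other difference vector, each meets only its own arc, and the upper caps have disjoint projections $J_e$. The result is $K_0$. Restoring the two caps of $e$ gives $K_e$.
\end{proof}

Scale the x-axis so that the balls project onto $[-1,1]$. Consider an algorithm that is correct with probability at least $2/3$ on every input, and let $e$ be a critical pair. The algorithm returns exactly $S$ points with probability at least $2/3$ under $K_0$, and with probability at most $1/3$ under $K_e$. With the same random choices, the two runs agree until $\psi$ is evaluated in $J_e$. So under $K_0$ it evaluates $\psi$ in $J_e$ with probability at least $1/3$.

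The intervals are disjoint, so by Lemma~\ref{lem:critical} the expected number of evaluations is $\Omega(q^4)$. For a given $n$, take the largest $q$ with $|P_0|\le n$ and add isolated points far away.

\begin{theorem}\label{thm:lower}
Suppose that an algorithm accesses the norm only by evaluating $\psi$, and for every norm and every set of $n$ points finds a maximum clique with probability at least $2/3$. Then on some input it makes $\Omega(n^{4/3})$ evaluations in expectation.
\end{theorem}

\section{Conclusion and Directions for Future Work}

We showed that a maximum clique in a unit disk graph can be found in $\Ot(n^{4/3})$ time, and that this exponent is optimal when the norm is given by an oracle. We have no matching lower bound for the Euclidean norm itself. A reduction from Hopcroft's problem of detecting a point--line incidence would be good evidence for one. We made no attempt to optimize the logarithmic factors. Our encoding by permutations needs unit weights, so a subquadratic algorithm for weighted points would require a further idea. Finally, Lemmas~\ref{lem:strip} and~\ref{lem:orders} both use that all disks have the same radius, and our results leave the case of arbitrary radii open.

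\end{document}
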